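\documentclass[10pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,bm,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\T}{{\mathbb T}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\cP}{{\mathcal P}}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\cG}{{\mathcal G}}
\newcommand{\be}{{\bm e}}
\newcommand{\bp}{{\bm p}}
\newcommand{\eps}{\varepsilon}
\newcommand{\vt}{\vartheta}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}
\newcommand{\Lip}{\operatorname{Lip}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}

\title{Discrete Bethe-Sommerfeld conjecture for all frequencies}
\author{Claude}
\date{Autonomous unpublished manuscript}

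\begin{abstract}
We prove a discrete Bethe-Sommerfeld theorem whose smallness threshold does not depend on the frequency. For a trigonometric polynomial $W$, the spectrum of $\Delta+\eps W(\theta+\bm n\cdot\alpha)$ on $\Z^2$ contains any given compact subset of $(-4,4)\setminus\{0\}$ as soon as $|\eps|\le\eps_0$, for every $\alpha$, whether rational, Diophantine or Liouville. The same holds on $\Z^d$, $d\ge2$, for a class of hopping terms. By duality, the two-frequency almost Mathieu operator at large coupling has no gaps in the corresponding energy range, with no arithmetic condition on the frequency.
\end{abstract}

\maketitle

\section{Introduction}
The Bethe-Sommerfeld conjecture, proved for smooth potentials by Parnovski \cite{P}, asserts that a periodic Schr\"odinger operator on $\R^d$, $d\ge2$, has finitely many gaps. On the lattice, small coupling takes the place of high energy. After work of Kr\"uger \cite{Kru} and Embree-Fillman \cite{EF} for $d=2$, Han and Jitomirskaya \cite{HJ} showed that a small periodic potential on $\Z^d$ opens at most one gap, near $0$. Their threshold comes from the overlap of the free bands, and it tends to zero as the periods grow.

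In this paper we consider the operators
\begin{equation}\label{defH}
(H_{\alpha,\theta}u)(\bm n)=\sum_{\bm k}\hat v(\bm k)u(\bm n+\bm k)+\eps W(\theta+\bm n\cdot\alpha)u(\bm n)
\end{equation}
on $l^2(\Z^d)$, where $v$ and $W$ are real trigonometric polynomials on $\T^d$ and $\T$. They are periodic for $\alpha\in\Q^d$ and quasi-periodic otherwise. The Laplacian has symbol $v=\sum_i2\cos2\pi x_i$. For $d=1$ and $W=2\cos2\pi\theta$, it gives the almost Mathieu operator, which has Cantor spectrum for all irrational $\alpha$ \cite{AJ}.

For $d\ge2$ one expects intervals instead. This is known for generic frequencies in the continuum (Karpeshina-Parnovski-Shterenberg \cite{KPS}) and for separable lattice potentials with Diophantine frequencies (Takase \cite{T}). The closest result concerns the dual operators $\Delta+\lambda v(x+j\alpha)$ on $l^2(\Z)$. Goldstein, Schlag and Voda \cite{GSV} proved the conjecture of Chulaevsky and Sinai \cite{CS} that the spectrum is an interval, for a class of analytic $v$, Diophantine $\alpha$, and $\lambda$ above a threshold depending on the Diophantine constants. Here we remove all conditions on the frequency.

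\begin{thm}\label{main}
Let $d=2$ and $v=2\cos2\pi x_1+2\cos2\pi x_2$. For every $W$ and every compact $\mathcal E\subset(-4,4)\setminus\{0\}$ there is $\eps_0>0$ such that the spectrum $\Sigma(H_{\alpha,\theta})$ contains $\mathcal E$ for all $|\eps|\le\eps_0$, all $\alpha\in\R^2$ and all $\theta\in\R$.
\end{thm}

\begin{thm}\label{maind}
The same holds for $d\ge2$ and $v=\sum_i2\lambda_i\cos2\pi x_i$ with $\lambda_i>\sum_{j>i}\lambda_j$ for all $i$, if $\mathcal E\subset(\min v,\max v)$ is compact and contains neither $0$ nor a critical value of $v$.
\end{thm}

\begin{cor}\label{dualcor}
Let $v,\mathcal E$ be as in either theorem. There is $\lambda_0$ such that the spectrum of $\Delta+\lambda v(x+j\alpha)$ on $l^2(\Z)$ contains $\lambda\mathcal E$ for all $\lambda\ge\lambda_0$, all $x$, and all $\alpha$ with $1,\alpha_1,\dots,\alpha_d$ rationally independent.
\end{cor}

In particular, one threshold serves periodic potentials of arbitrarily large period. The energy $0$ has to be excluded (Section \ref{examples}). Unlike \cite{GSV}, we say nothing about the edges of the spectrum, and we do not treat the isotropic Laplacian for $d\ge3$.

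Both theorems follow from a general statement. Consider two conditions on $v$ and $E_0\in\R$.
\begin{enumerate}
\item[(A)] $E_0$ is a regular value of $v$. For some direction $\xi$, the set of points of $\{v=E_0\}$ with normal parallel to $\xi$ is non-empty, and the second fundamental forms at these points, taken with respect to $\xi$, are non-degenerate and pairwise distinct.
\item[(B)] For each $\be\in\R^d\setminus\{0\}$ there is $T\in\R$ such that $v\ne E_0$ on $\R^d+iT\be$.
\end{enumerate}

\begin{thm}\label{general}
Let $d\ge2$ and assume {\rm(A)}. Assume also that either {\rm(B)} holds, or $v$ is as in Theorem \ref{main} and $E_0\neq0$. For every $W$ there is $\eps_0>0$ such that $[E_0-\eps_0,E_0+\eps_0]\subset\Sigma(H_{\alpha,\theta})$ for all $|\eps|\le\eps_0$, $\alpha$ and $\theta$.
\end{thm}

The strategy is to follow the Fermi surface of the dual operator from scale to scale. A gap can open only if each sheet cancels against a translated sheet of opposite orientation, and two such sheets have the same slope and Hessian. We therefore record the distribution of slopes and Hessians, both with and without orientation. At scales where large deviation estimates hold, called \emph{admissible}, these distributions are conserved.

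The difficulty arises when $\alpha$ is extremely close to a rational vector. Each sheet then splits into a Wannier-Stark ladder of uncontrolled degree. We show that simple sheets keep their Hessians, while multiple sheets at least keep their slopes. We then restrict to slopes at which the unoriented mass leaves no room for a multiple sheet.

This is encoded in a property $\cP(n,t)$ of the scale $n$, defined in Section \ref{prop} together with the constant $t_0$. Our two key lemmas are as follows. In both, $n$ is admissible and $\cP(n,t)$ holds with $t_0\le t\le2t_0$.

\begin{lemma}\label{key1}
$\cP(M,t+n^{-1/3})$ holds for $M=\lceil\exp(\log^2n)\rceil$.
\end{lemma}

\begin{lemma}\label{key2}
If $\bp/q$ has order $q\le n$ in $\T^d$ and $0<b=|q\alpha-\bp|\le\exp(-\frac12\log^2n)$, then $\cP(\lceil b^{-2}\rceil,t+n^{-1/3})$ holds.
\end{lemma}

Several ingredients have known ancestors. Counting oriented crossings to second order is in the spirit of the perturb-and-count argument of \cite{HJ}. Translation invariants of oriented boundaries are used for bounded remainder sets in \cite{GL}. Lemma \ref{AP} is a form of the avalanche principle \cite{GS}, and our large deviation estimate adapts \cite{BG} and the complexification of \cite{He,SS}. Lyapunov exponents at arbitrary frequency vectors were first controlled by Bourgain \cite{B}.

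\section{Preliminaries}

\subsection{Conventions}
We may assume that $\eps>0$ and that $W$ has mean zero and degree $R\ge1$. Fix $E$ close to $E_0$ and replace $v$ by $v-E$, so that the goal is $0\in\Sigma(H_{\alpha,\theta})$. Constants $C,c>0$ depend only on the symbol, $W$ and $E_0$. The number $L=\log(1/\eps)$ is large, all scales are at least $L$, and $|\cdot|$ is the sup norm. Unless stated otherwise, $\alpha\in\Q^d$.

Write $m=d-1$ and $z=(\zeta,w)\in\C\times\C^m$. After a change of variables in $GL(d,\Z)$, the highest and lowest powers of $e^{2\pi i\zeta}$ in $v$ have monomial coefficients. No change is needed in Theorem \ref{main}. Since (A) is open in $\xi$, we may also assume that near the points in (A) the Fermi surface consists of graphs $\zeta=\psi(w)$. At these points the graphs have a common gradient $s_0$ and distinct invertible Hessians $K_1,\dots,K_l$. Put
\[
a_i=|\det K_i|^{-1},\qquad a=\textstyle\sum_ia_i .
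\]
Let $\Omega=\{z\in\C^d/\Z^d:|\Im z|\le y_0\}$, with $y_0>0$ small.

\subsection{Determinants}
The dual operator on $l^2(\Z)$ is
\[
(\hat H_zu)(j)=v(z+j\alpha)u(j)+\eps\sum_k\hat W(k)u(j-k).
\]
Let $P_\pm$ be Hermitian $R\times R$ matrices of norm at most $1$, to be chosen below. Restrict $\hat H_z$ to an interval $I$, and add $\eps P_-$ and $\eps P_+$ on its first and last $R$ sites. Let $f_I(z)$ be the determinant of this matrix, and put
\[
f_n=f_{[1,n]},\qquad g_n=f_{n+1}/f_n.
\]
Then $f_{I+j}(z)=f_I(z+j\alpha)$. For real $x$, let $\cN[f_I](x)$ be the number of negative eigenvalues of the matrix. We treat $v$ as a $1\times1$ determinant, and extend $\cN$ additively to products and quotients of real translates.

We call $z$ \emph{$(n,N,\vt')$-good} if $|f_I(z)|\ge\eps^{\vt'|I|}$ for all $I\subset[1,N]$ with $n\le|I|\le2n$. Let $\vt_0=1/(10R)$.

\begin{lemma}\label{AP}
Fix $\vt'\in(0,\vt_0]$, and let $z\in\Omega$ be $(n,N,\vt')$-good. Then $|f_I(z)|\ge\eps^{4\vt'|I|}$ for all $I\subset[1,N]$ with $|I|\ge n$, and
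\begin{equation}\label{ap1}
g_j(z)=g_n(z+(j-n)\alpha)\exp O(e^{-n}),\qquad n\le j<N.
\end{equation}
Hence, if $1\le p\le n$ and $N=n+Jp$,
\begin{equation}\label{ap2}
f_N(z)=f_n(z)\prod_{i=0}^{J-1}\frac{f_{n+p}}{f_n}(z+ip\alpha)\,\exp O(Ne^{-n}).
\end{equation}
The error factors have single-valued logarithms. For real $z$, the corresponding identities for $\cN$ hold exactly.
\end{lemma}

\begin{proof}
Expand the logarithm of
\[
\rho=\frac{f_{[1,j+1]}f_{[2,j]}}{f_{[1,j]}f_{[2,j+1]}}=\frac{g_j(z)}{g_{j-1}(z+\alpha)}
\]
in powers of $\eps$, as a sum over closed paths. A path cancels unless it comes within $R$ of both ends, and then it has at least $(j-1)/R$ steps. So the numerator minus the denominator vanishes to this order at $\eps=0$. It is bounded by $C^j$ for complex $|\eps|\le1$, hence by $C^j\eps^{(j-1)/R}$.

Suppose the lower bound is known for lengths up to $j$. Then $|\rho-1|\le e^{-2j}$. Iterating gives \eqref{ap1} up to $j$, also on subintervals. Thus $f_{j+1}$ is, up to the error factors, one determinant of length in $[n,2n)$ times translates of $f_{2n}/f_n$. Each of the latter is at least $\eps^{2\vt'n}C^{-n}$ in modulus. This gives the lower bound for length $j+1$.

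For real $z$, replace $v$ by $v-iy$, $y\ge0$. A determinant of length $j$ does not decrease in modulus, and is at least $y^j$. So $|\rho-1|\le\frac12$ for all $y\geq0$. Following $\arg\rho$ from $y=\infty$ to $y=0$ gives $\cN[\rho]=0$.
\end{proof}

Harnack's inequality for $Cj-\log|f_j|$ gives the following.
\begin{enumerate}
\item[(H)] Suppose that $f_j$ has no zeros in a ball of radius $\delta$ in $\Omega$, and that $|f_j|\ge\eps^{\vt'j}$ there outside a set of volume $c\delta^{2d}$. Then $|f_j|\ge\eps^{2\vt'j}$ at the center.
\end{enumerate}

\subsection{Large deviations}
Fix a small constant $\vt>0$; it is specified in Step 2 of Section \ref{res}. Let $A_j(z)$ be the $2R\times2R$ transfer matrices of $\hat H_zu=0$, and put
\[
M_n=(\eps\hat W(R))^n\,\textstyle\bigwedge^R(A_n\cdots A_1),\qquad U_n=\log\|M_n\|.
\]
The function $U_n$ is plurisubharmonic. Since $\|A_j^{\pm1}\|\le C/\eps$ on bounded strips, we have there
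\begin{equation}\label{inv}
|U_n(z+\alpha)-U_n(z)|\le CL.
\end{equation}

The matrices $P_\pm$ amount to boundary conditions, and Gaussian elimination gives $|f_n|=|\langle\pi_+,M_n\pi_-\rangle|$. Here the coordinates of $\pi_\pm$ are the minors, of all orders, of $P_\pm$ multiplied by a fixed invertible matrix. These are linearly independent polynomials, so $\max_{P_\pm}|f_n|\asymp\|M_n\|$. With $v_j=v(z+j\alpha)$ it follows that
\begin{equation}\label{diag}
U_n\le\sum_j\log(1+|v_j|)+Cn,\qquad U_n\ge\sum_j\log|v_j|-Cn\ \text{ if all }|v_j|\ge\eps^{1/2}.
\end{equation}
By the Remez inequality \cite{BrG}, the proportion of $P_\pm$ with $|f_n(z)|\le t\|M_n(z)\|$ is at most $Ct^c$. By Fubini's theorem we can fix $P_\pm$ so that
\begin{equation}\label{bc}
\vol\{z\in\Omega:\log|f_n|<U_n-\vt nL/2\}\le e^{-n}\qquad\text{for all }n\ge L.
\end{equation}

\begin{lemma}\label{pos}
Let $q\alpha=\bp+b\be$ with $|\be|=1$ and $0<b\le1/2$, and let $\Lambda=nb/q\ge Lq$. For each $z\in\Omega$ there is $\tau$ with $|\Re\tau|\le C\log\Lambda$, $|\Im\tau|\le C$ and $U_n(z+\tau\be)\ge-Cn$.
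\end{lemma}

Under (B), this follows from \eqref{diag} and compactness, with $\tau=iT$. The remaining case and the next lemma are proved in the appendix.

\begin{lemma}\label{oned}
Let $u\le0$ be subharmonic in $|\tau|<10\ell$, with $u(\tau_0)\ge-A$ for some $|\tau_0|\le\ell$. Let $0<b\le\ell$. Then $\max_{0\le j\le\ell/b}u(\tau+jb)\ge-CA$ for all $|\tau|\le\ell$ outside a set of area $C\ell^2e^{-\ell/b}$.
\end{lemma}

In the setting of Lemma \ref{pos}, translation by $q\alpha$ moves $\tau$ by $b$. By \eqref{inv}, moving it by $C\log\Lambda$ changes $U_n$ by at most $CnL\Lambda^{-1}\log\Lambda=o(nL)$. Lemma \ref{oned} on the lines $z+\C\be$, together with \eqref{bc}, therefore gives
\begin{equation}\label{ldt}
\vol\{z\in\Omega:|f_n|<\eps^{\vt n}\}\le Ce^{-c/b}+e^{-n},\qquad n\ge Lq^2/b.
\end{equation}

We call $n\ge L$ \emph{admissible} if
\[
\vol\{z\in\Omega:|f_j|<\eps^{\vt j}\}\le\exp(-\log^9n)\qquad\text{for }n\le j\le2n.
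\]

\begin{lemma}\label{adm}
The scale $\lceil L\rceil$ is admissible. If $n\ge L$ and $M=\lceil\exp(\log^2n)\rceil$ is not admissible, then some $\bp/q$ of order $q\le n$ has $b=|q\alpha-\bp|\le\exp(-\frac12\log^2n)$. For any such $\bp/q$ with $b>0$, all scales in $[n^3/b,b^{-3}]$ are admissible.
\end{lemma}

\begin{proof}
The first claim follows from $\vol\{|v|<\eps^{\vt/2}\}\le\eps^c$ and diagonal dominance. The last follows from \eqref{ldt}.

For the second, let $1=q_0<q_1<\cdots$ be the best approximation denominators of $\alpha$, and $b_k=\dist(q_k\alpha,\Z^d)$. Take the least $k$ with $Mb_k<Lq_k^2$. If $k\ge1$, then \eqref{ldt} applies to $q_{k-1}$, so $1/b_{k-1}\le C\log^9M$. Dirichlet's theorem gives $q_k\le Cb_{k-1}^{-d}\le n$. In either case $b_k\le n^3/M$.
\end{proof}

\subsection{Roots and their jets}
A \emph{product of size $D$} is a product $\Phi$ of real translates of our determinants, of total length at most $D$. For $|\Im w|\le1$, the function $\Phi(\cdot,w)$ has at most $CD$ roots in $\C/\Z$, all with $|\Im\zeta|\le C$.

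We use the following count. Let an analytic hypersurface have at most $D$ points on almost every coordinate line in a neighborhood of a product of planar rectangles. Tile the $i$-th rectangle by $n_i$ squares. Then the number of product cells whose fixed dilates meet the hypersurface is at most
\begin{equation}\label{cells}
CD\sum_j\prod_{i\ne j}n_i.
\end{equation}
Indeed, rescale the squares to unit size. By Lelong's bound, each such cell accounts for a definite volume of the hypersurface. By Wirtinger's formula, that volume is the sum of the volumes of the coordinate projections, counted with multiplicity \cite{Ch}.

\subsubsection*{Clear cubes}
Given a real unit vector $\be$, take well-conditioned real linear coordinates $z=\tau\be+u$, $u\in\C^m$. Tile a bounded part of the real $u$-space by cubes of side $\delta$. For a given cube, consider the points within $\delta$ of $\{\Phi=0\}$ that have $u$ within $\delta$ of the cube, $|\Re\tau|\le D$ and $|\Im\tau|\le1$. The cube is \emph{clear} if their $\tau$-coordinates are covered by $\delta^{-1/4}$ squares of side $C\sqrt\delta$.

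An exponential sum with $k$ frequencies bounded by $D$ has $O(k+D)$ zeros in a unit disc \cite{Ti}. So \eqref{cells}, with squares of side $\sqrt\delta$ in $\tau$ and of side $\delta$ in $u$, shows that
\begin{equation}\label{clear}
\text{the cubes that are not clear have total measure at most }D^C\delta^{1/4}.
\end{equation}

\subsubsection*{Clusters}
Let $r\le D^{-C}$ and $\exp(-r^{-1/2})\le h\le r^{100}$. Tile $\T^m$ by cubes of side $r$. A cube is \emph{regular} if the $\zeta$-discriminant of the square-free part of $\Phi$ has no complex zero within $r^{1/4}$ of its center. By \eqref{cells}, the other cubes have total measure at most $r^{1/5}$.

On the complex ball of radius $Cr$ about the center of a regular cube, the roots are holomorphic functions $\psi(w)$ with $|\partial^k\psi|\le Cr^{-k/4}$. Distinct roots do not meet. So each root is real on the whole cube or nowhere on it.

Link two roots if they are within $2h$ at the center, and call the connected classes \emph{clusters}. By Harnack's inequality, $C-\log|\psi-\psi'|$ changes by a factor $1+O(r^{3/4})$ over the ball. Hence roots in different clusters stay $h$ apart. Roots in one cluster stay within $CDh$ of their mean $\varphi$, and they agree with $\varphi$ in $C^2$ up to $h^{1/2}$.

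The \emph{contour} of a cluster is the boundary of the union of the discs of radius $h/2$ about its roots. It lies at distance at least $hr$ from $\{\Phi=0\}$. A cluster is \emph{real} if it is invariant under conjugation for real $w$. The roots of the other clusters have $|\Im\psi|\ge h/2$.

\subsubsection*{The two measures}
For real $w$, the \emph{jet} of a root is $(\Im\psi,\nabla\psi,\nabla^2\psi)$, and its \emph{slope} is $s=\Re\nabla\psi$. The root is \emph{$\eta$-real} if $|\Im\psi|+|\Im\nabla\psi|\le\eta$. The \emph{jump} of a real root is
\[
\iota=\cN[\Phi](\psi+0,w)-\cN[\Phi](\psi-0,w).
\]
It is constant over a regular cube, and $|\iota|$ is at most the multiplicity.

A \emph{test function} is a Lipschitz function $\chi$ of the jet, with $|\chi|\le1$, that vanishes for $|\Im\psi|>y_0/4$. Put
\[
\nu[\Phi](\chi)=\int_{\T^m}\sum_{\text{roots}}(\text{multiplicity})\,\chi\,dw,\qquad
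\sigma[\Phi](\chi)=\int_{\T^m}\sum_{\text{real roots}}\iota\,\chi\,dw,
\]
and $\mu=(\nu,\sigma)$. The \emph{mass} of a set of roots is its $\nu$-measure. These measures are invariant under real translations, and they extend additively to quotients. Write $\mu_n=(\nu_n,\sigma_n)=\mu[g_n]$.

Let $F$ be a quotient of factors of $\Phi$. Suppose that $F$ has a single-valued logarithm on the contour of a cluster, and that $\cN[F]=0$ at the real points of the contour. Then the multiplicities of $F$ in the cluster sum to zero, and so do its jumps. For that $w$, the cluster then contributes at most $D^Ch^{1/2}\Lip\chi$ to $\mu[F](\chi)$. We say that it \emph{cancels}.

\begin{lemma}\label{stab}
Let $n$ be admissible and $M=\lceil\exp(\log^2n)\rceil$. Then
\[
|\mu_j(\chi)-\mu_n(\chi)|\le\exp(-\log^3n)(1+\Lip\chi),\qquad n\le j\le M.
\]
If $\chi\ge0$ and $\Lip\chi\le M^C$, then $\nu_n(\chi)\ge-Cn/M$.
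\end{lemma}

\begin{proof}
Let $\Phi$ be the product of all $f_I$ with $I\subset[1,M+1]$ and $|I|\ge n$. Take $r=\exp(-\log^4n)$ and $h=\exp(-\log^5n)$. By (H), the points of the contours with $|\Im\zeta|\le y_0/2$ are $(n,M+1,2\vt)$-good. By \eqref{ap1}, these clusters cancel for $F=g_j/g_n(\cdot+(j-n)\alpha)$. The irregular cubes contribute $O(Mr^{1/5})$. The second claim follows from $\nu[f_n]+\sum_{j=n}^{M-1}\nu_j=\nu[f_M]\ge0$.
\end{proof}

Fix a constant $B$, large enough for the next two lemmas. A \emph{cutoff at scale $n$} is a function $0\le\omega\le1$ of the Hessian, with $\Lip\omega\le n$, supported in a small fixed ball about one of the $K_i$. Let $\sigma_n^\omega$ be the image of $\omega\sigma_n$ in the space of slopes. We write $\|\cdot\|_Q$ for total variation on $Q$.

\begin{lemma}\label{reg}
For any family of disjoint cubes $Q$ of side $n^{-B}$, there are constants $c(Q)$ such that $\sum_Q\|\sigma_n^\omega-c(Q)ds\|_Q\le n^{-d-2}$.
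\end{lemma}

\begin{proof}
Take $\Phi=f_nf_{n+1}$ and $r=n^{-C}$, so that the irregular cubes carry mass at most $n^{-d-3}$. Over a regular cube, the Hessian of a root varies by $O(r^{1/4})$. If it meets the support of $\omega$, then $\nabla\psi$ is bi-Lipschitz on the cube. A real root then contributes the density $\iota\omega/|\det\nabla^2\psi|$ on the image of the cube. The sum of these densities has $BV$ norm at most $n^C$. Now apply the Poincar\'e inequality.
\end{proof}

\begin{lemma}\label{crofton}
Let $f$ be a real translate of $f_N$, $N\le n$, and let $\kappa,\gamma\in[1/n,1]$. Let $X$ be a union of real tubes of direction $\be=(e_1,e')$ and length at most $C$, whose cross-sections are cubes of side $\gamma$ and total measure $A$. Consider the roots of $f$ with $(\Re\psi,w)\in X$ and $|e_1-s\cdot e'|\ge\kappa$ that are either real, or $2n^{-B}$-real with $|s-s_0|\le1$. Their mass is at most
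\[
C\kappa^{-m}NA\log(2/\gamma)+1.
\]
\end{lemma}

\begin{proof}
Factoring $f$ in $e^{2\pi i\zeta}$ shows that the average of $\log|f|$ over a real cube of side $\gamma$ is at least $-CN\log(2/\gamma)$. Let $Z(u)$ be the number of zeros of $f$ within distance $1$ of a tube on the line $u+\C\be$. By Jensen's formula, the integrals of $Z$ over the doubled cross-sections sum to at most $CNA\log(2/\gamma)$. For real roots, the area formula finishes the proof.

For the other roots take $r=n^{-C}$, so that the irregular cubes carry mass at most $1$. Subdivide the regular cubes into cubes of side $\rho=r^2\ge2n^{-B}$. A \emph{piece} is a root over such a small cube that satisfies the stated conditions, including $|s-s_0|\le1$, at some point. Its gradient is almost constant over distances $C\rho/\kappa^2$. So it extends to a graph $\tau=\tau(u)$, with $|\nabla\tau|\le C/\kappa$, over a complex ball of radius $C\rho$ with real center. Thus each piece has mass $\rho^m$ and produces a zero for a set of real $u$ of measure at least $\rho^m$. Each zero comes from at most $C\kappa^{-m}$ pieces.
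\end{proof}

\subsection{The inductive property}\label{prop}
For a cube $Q$ of side $n^{-B}$ in the space of slopes, fix a test function $\chi_Q\ge0$ with $\Lip\chi_Q\le n^{B+2}$, as follows. It equals $1$ on the $n^{-B}$-real roots with slope in the concentric cube $(1-1/n)Q$. It is supported on the $2n^{-B}$-real roots with slope in $Q$.

We say that $\cP(n,t)$ holds if there are such a cube $Q$ within $1/L$ of $s_0$, cutoffs $\omega_i$ at scale $n$ supported within $t$ of $K_i$, and constants $c_i$, such that
\begin{gather}
\nu_n(\chi_Q)\le(a+t)|Q|,\label{Pa}\\
\|\sigma_n^{\omega_i}-c_i\,ds\|_Q\le|Q|/n,\qquad|c_i|\ge a_i-C_1t\qquad(1\le i\le l).\label{Pb}
\end{gather}
The constant $C_1\ge1$ is fixed in Step 6 of Section \ref{res}. Then $t_0>0$ is fixed and small; in particular $|c_i|\ge a_i/2$ for $t\le2t_0$. Finally, $E$ is taken close to $E_0$ and $L$ large.

\subsection{Nearly periodic frequencies}\label{per}
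Let $n$ be admissible. Suppose that
\[
\alpha=\alpha_0+(b/q)\be,\qquad|\be|=1,\qquad0\le b\le\exp(-\tfrac12\log^2n),
\]
where $\alpha_0$ has order $q\le n$. Let
\[
r,\ h,\ \ell_2,\ \ell_1,\ \delta\quad\text{be}\quad\exp(-\log^\beta n)\quad\text{with}\quad\beta=1.1,\ 1.2,\ 1.4,\ 1.6,\ 1.8,
\]
respectively, with $r$ rounded so that $1/r\in q\Z$. Each of $1/n,r,h,\ell_2,\ell_1,\delta,b$ is smaller than any fixed power of the preceding one. Put
\[
\Phi=\prod_{i=0}^{q-1}\prod_{j=n}^{2n}f_j(\cdot+i\alpha_0),\qquad\Theta=\prod_{i=0}^{q-1}g_n(\cdot+i\alpha_0).
\]
We form the clusters of $\Phi$, keeping those that meet $|\Im\zeta|\le y_0/3$. Translation by $\alpha_0$ permutes them, with orbits of exactly $q$ elements. Let $k(\cC)$ and $\iota(\cC)$ be the total multiplicity and the total jump of $\Theta$ in a cluster $\cC$. They are constant on orbits.

Since $z+i\alpha=z+(ib/q)\be+i\alpha_0$, (H) gives the following, for $|\Im z|\le y_0/2$.
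\begin{enumerate}
\item[(G)] If the segment $z+[0,Nb/q]\be$ stays at distance at least $\delta$ from $\{\Phi=0\}$, then $z$ is $(n,N,2\vt)$-good.
\end{enumerate}
Suppose that $Nb/q\le2\ell_2$. Over a regular cube, the roots of $f_N$ with $|\Im\zeta|\le y_0/2$ then lie within $h/4$ of those of $\Phi$. On a contour, $g_n(\cdot+i\alpha)$ and $g_n(\cdot+i\alpha_0)$ have the same winding number and the same $\cN$ for $0\le i\le N$. So \eqref{ap2} with $p=1$ shows that
\begin{equation}\label{count}
f_N\text{ has }\frac Nqk(\cC)+O(n^2)\text{ roots in }\cC,\text{ of total jump }\frac Nq\iota(\cC)+O(n^2).
\end{equation}
We may take $N/q\gg n^2$, so $k(\cC)\ge|\iota(\cC)|$.

Let $\nu^0$ and $\sigma^0$ be the measures obtained by integrating the jets of the means $\varphi$ of the real clusters, with weights $k(\cC)/q$ and $\iota(\cC)/q$. Since $\mu_n=\mu[\Theta]/q$, we have
\begin{equation}\label{model}
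\sigma_n(\chi)=\sigma^0(\chi)+O(\mathfrak e),\qquad\nu_n(\chi)\ge\nu^0(\chi)-O(\mathfrak e)\ \text{ for }\chi\ge0,
\end{equation}
where $\mathfrak e=r^{1/6}+h^{1/3}\Lip\chi$.

\section{Proof of Theorem \ref{general}}
Let $\alpha$ have order $q$. We start from the admissible scale $n=\lceil L\rceil$, for which $\cP(n,t_0)$ is proved in Section \ref{nonres}. As long as $n<q$, we pass to a larger admissible scale. We use Lemma \ref{key1} if $M$ is admissible, and Lemmas \ref{adm} and \ref{key2} otherwise; in the latter case $b>0$ because $n<q$. The scales grow faster than exponentially, so $t$ stays below $2t_0$. We arrive at an admissible $n\ge q$ satisfying $\cP(n,t)$.

Apply Section \ref{per} with $b=0$. By \eqref{Pb} and \eqref{model}, some real cluster has $\iota\ne0$. So its contour contains real points $x,x'$ with $\cN[\Theta](x)\ne\cN[\Theta](x')$. By (G) and Lemma \ref{AP}, at each of them
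\begin{equation}\label{ids}
\cN[f_N]/N\to\cN[\Theta]/q,\qquad|f_N|\ge\eps^{8\vt N}.
\end{equation}

Let $\hat H_x^\theta$ be $\hat H_x$ on $\Z/q\Z$, with $\hat W(k)$ replaced by $e^{2\pi ik\theta}\hat W(k)$. Floquet-Bloch decomposition gives
\[
\Sigma(H_{\alpha,\theta})=\bigcup_x\Sigma(\hat H_x^\theta).
\]
Also, the eigenvalue distributions of the truncations of $\hat H_x$ converge to the $\theta$-average of those of $\hat H_x^\theta$. By upper semicontinuity and \eqref{ids}, $\max_\theta|\det\hat H_x^\theta|\ge\eps^{8\vt q}$.

The terms of this determinant that depend on $\theta$ have order at least $q/R$ in $\eps$. So it varies with $\theta$ by at most $C^q\eps^{q/R}$, and it never vanishes. Hence, for every $\theta$, the matrix $\hat H_x^\theta$ has exactly $\cN[\Theta](x)$ negative eigenvalues. The same holds at $x'$. The two numbers differ, so an eigenvalue crosses $0$ between $x$ and $x'$. Thus $0\in\Sigma(H_{\alpha,\theta})$.

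Now let $\alpha\notin\Q^d$, so that $\Sigma(H_{\alpha,\theta})$ does not depend on $\theta$. For rational $\alpha'$, localize an approximate null vector by a partition of unity at scale $N$. This gives a unit vector $u$, supported in a box of side $CN$, with $\|H_{\alpha',\theta}u\|\le C/N$. Moving the box to the origin only changes $\theta$. Let $\alpha'\to\alpha$, and then $N\to\infty$. $\hfill\Box$

\section{Proof of Lemma \ref{key1}}\label{nonres}
Fill $(1-1/n)Q$, up to a boundary layer, with disjoint cubes $Q'$ of side $M^{-B}$. By \eqref{Pb} and Lemma \ref{stab},
\[
\sum_{Q'}\big|\sigma_M(\chi_{Q'}\omega_i)-c_i|Q'|\big|\le C|Q|/n.
\]
Combining this with Lemma \ref{reg} at scale $M$, we see that all but a fraction $Cn^{-1/2}$ of the cubes satisfy, for all $i$,
\[
\|\sigma_M^{\omega_i}-c_i(Q')ds\|_{Q'}\le|Q'|/M,\qquad|c_i(Q')-c_i|\le Cn^{-1/2}.
\]
Let $\chi$ be the sum of $\chi_{Q'}$ over these cubes. Since $\chi\le\chi_Q$, Lemma \ref{stab} and \eqref{Pa} give $\nu_M(\chi)\le(a+t+1/n)|Q|$. Hence one of these cubes has $\nu_M(\chi_{Q'})\le(a+t+Cn^{-1/2})|Q'|$. $\hfill\Box$

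\subsection*{The initial scale}
Let $n=\lceil L\rceil$. Take $\Phi=f_nf_{n+1}\prod_{j=1}^{n+1}v(\cdot+j\alpha)$, with $r,h$ as in Lemma \ref{stab}. On the contours, $|v(\cdot+j\alpha)|\ge ch^C\ge\eps^{1/2}$. By diagonal dominance, the clusters cancel for $g_n/v(\cdot+(n+1)\alpha)$. So the estimate of Lemma \ref{stab} holds for $\mu_n-\mu[v]$.

Let $Q$ be the cube of side $1/L$ about $s_0$. Since $0$ is a regular value of $v$, the $2n^{-B}$-real roots of $v$ with slope in $Q$ are real. There are exactly $l$ of them for each slope, and their Hessians tend to the $K_i$ as $E\to E_0$ and $L\to\infty$. Let $\omega_i=1$ near $K_i$. On $Q$, the slope density of $\nu[v]$ is then $a+o(1)$. That of $\omega_i\sigma[v]$ is $\pm a_i+o(1)$, with oscillation $O(1/L)$. The selection above, with $\mu[v]$ and $\mu_n$ in place of $\mu_n$ and $\mu_M$, gives $\cP(n,t_0)$.

\section{Proof of Lemma \ref{key2}}\label{res}
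We use the notation of Section \ref{per}, and put
\[
n^+=\lceil b^{-2}\rceil,\quad N_1=q\lfloor\ell_1/b\rfloor,\quad N_2=N_1\lfloor\ell_2/\ell_1\rfloor,\quad N_3=N_1\Big\lceil\frac{n^3}{bN_1}\Big\rceil.
\]
Let $J=N_2/q$, $\eta=2(n^+)^{-B}$ and
\[
\bar\mu=(\bar\nu,\bar\sigma)=\mu[f_{N_2}]/N_2.
\]
A quantity is \emph{small} if it is $O(h^c)$. It is then less than any fixed power of $r$. We apply Lemma \ref{crofton} with $n^+$ in place of $n$.

\subsection*{Step 1: slopes at which the relevant sheets are simple}
Fill $(1-1/n)Q$ with cubes $Q_1$ of side $r^4$, and let $\kappa=n^{-2B}$. Discard $Q_1$ in each of the following cases.
\begin{itemize}
\item It contains a slope with $|e_1-s\cdot e'|<2\kappa$.
\item For some $i$, the measure $\omega_i\sigma^0$ vanishes over $Q_1$.
\item It is within $r^3$ of the boundary of the image of a regular cube under $\nabla\varphi$, for a real cluster whose Hessian meets the support of some $\omega_i$.
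\end{itemize}
Each case removes a fraction $O(1/n)$ of the cubes. For the second, this follows from \eqref{Pb} and \eqref{model}. For the third, the neighborhoods of the boundaries have total measure at most $n^Cr^2$.

Let $\nu^{\rm irr}$ be the part of $\bar\nu$ that lies over irregular cubes. Its mass is at most $Cr^{1/5}$. By \eqref{Pa} and \eqref{model}, one of the remaining cubes satisfies
\begin{equation}\label{Q1}
(\nu^0+\nu^{\rm irr})(\text{slope in }Q_1)\le(a+t+C/n)|Q_1|.
\end{equation}

For each $i$ there is a real cluster $\cC_i$ with the following properties: $\iota(\cC_i)\ne0$, its Hessian is within $t+Cr^{1/4}$ of $K_i$, and its slopes cover the $r^3$-neighborhood of $Q_1$. The orbit of $\cC_i$ contributes at least $k(\cC_i)(a_i-Ct)|Q_1|$ to \eqref{Q1}. Since $t_0$ is small and $\sum_i a_i=a$, we conclude that
\begin{equation}\label{simple}
k(\cC_i)=1,\qquad\iota(\cC_i)=\pm1.
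\end{equation}

\subsection*{Step 2: large deviations at scale $N_1$}
Consider the clear cubes for $\Phi$, $\be$ and $\delta$. Let $z$ have $u$ within $\delta$ of a clear cube, with $\Re\tau$ bounded and $|\Im z|\le y_0/4$. For some $\tau_0\in i[0,\delta^{1/5}]$, the segment $z+\tau_0\be+[0,3n^3]\be$ stays at distance $\delta$ from $\{\Phi=0\}$. By (G) and Lemma \ref{AP},
\[
U_j(z+\tau_0\be+i\alpha)\ge-C\vt jL\qquad\text{whenever }j\ge n,\ i\ge0,\ i+j\le2N_3.
\]
Apply Lemma \ref{oned} with $\ell=\vt\ell_1$. By \eqref{inv}, the translations in that lemma cost at most $CLq\ell/b\le C\vt N_1L$. Together with \eqref{bc}, this shows that all such $z$ outside a set of volume $\exp(-b^{-1/2})$ are $(N_1,2N_3,C_*\vt)$-good. Here $C_*\ge1$ does not depend on $\vt$. We fix $\vt=\vt_0/(2C_*)$.

Let $\Phi'$ be the product of the $f_I$ with $I\subset[1,2N_3]$ and $|I|\ge N_1$, and let $\delta'=\exp(-b^{-1/4})$. Then (H) gives the following, for $|\Im z|\le y_0/5$.
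\begin{enumerate}
\item[(G$'$)] If $u$ is within $\delta/2$ of a clear cube and $\dist(z,\{\Phi'=0\})\ge\delta'$, then $z$ is $(N_1,2N_3,\vt_0)$-good.
\end{enumerate}

\subsection*{Step 3: reduction to $f_{N_2}$}
Let $\chi$ be supported on the $\eta$-real roots with slope in $Q_1$, and let $\Lip\chi\le(n^+)^C$. We claim that
\begin{equation}\label{reduce}
\mu_{n^+}(\chi)-\bar\mu(\chi)\quad\text{is small.}
\end{equation}

For $N\in\{N_2,N_3,2N_3\}$, let $F$ be the quotient of $f_N$ by the product in \eqref{ap2}, taken with $n=p=N_1$. Form the clusters of $\Phi'$ with parameters $\exp(-b^{-1/10})$ and $\exp(-b^{-1/5})$. By (G$'$), a cluster cancels for $F$ if it contains an $\eta$-real root located over a clear cube. By \eqref{clear} and Lemma \ref{crofton}, the other roots of the factors of $F$ in the support of $\chi$ have mass at most $N\delta^{1/5}$. Therefore
\[
\frac{\mu[f_N](\chi)}N=\frac{\mu[f_{2N_1}](\chi)-\mu[f_{N_1}](\chi)}{N_1}+O\Big(\frac{N_1}N+\delta^{1/5}\Big).
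\]
So $\bar\mu(\chi)$ differs by a small amount from $(\mu[f_{2N_3}]-\mu[f_{N_3}])(\chi)/N_3$. The latter is an average of the $\mu_j(\chi)$ over $N_3\le j<2N_3$. The scale $N_3$ is admissible and $n^+\le N_3^2$, so Lemma \ref{stab} gives \eqref{reduce}.

\subsection*{Step 4: all sheets keep their slopes}
Consider the roots of $f_{N_2}$ over regular cubes that are real, or $\eta$-real with slope in $Q_1$. They lie in real clusters. We claim that, outside a set of small $\bar\nu$-measure, they satisfy
\begin{equation}\label{slope}
|s-\nabla\varphi(w)|\le h^{c}.
\end{equation}

Subdivide the regular cubes into cubes of side about $\sqrt h$. Over one of these, the roots in a given cluster lie within $\gamma=h/r$ of the tangent plane to $\varphi$ at the center. Let $p$ be the slope of this plane; then $|p|\le1/r$. For $1\le j\le m$, the slab is covered by tubes of width $\gamma$ in the tangent direction whose components are $p_j$ along $\zeta$ and $1$ along $w_j$. Their total cross-section is at most $C(\sqrt h/r)^{m-1}\gamma$.

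A root with $|s_j-p_j|\ge h^c/2$ is transversal to this direction, with constant $ch^cr$. Apply Lemma \ref{crofton}, and sum over $j$, the small cubes and the clusters. The exceptional $\bar\nu$-measure is at most $r^{-C}h^{1/2-mc}$, which proves the claim for small $c$.

By \eqref{count}, \eqref{Q1} and \eqref{slope},
\begin{equation}\label{total}
\bar\nu\big(\eta\text{-real, slope in }(1-1/n)Q_1\big)\le(a+t+C/n)|Q_1|.
\end{equation}

\subsection*{Step 5: simple sheets keep their Hessians}
Let $\cC$ be in the orbit of $\cC_i$. Let $V$ be the set of $w$ in its cube with $\nabla\varphi(w)$ within $r^3/2$ of $Q_1$. Near $V$ the roots of $\cC$ are transversal to $\be$. So $\zeta=\varphi(w)$ is a graph $\tau=\tau_\varphi(u)$ over a complex ball of radius $c\kappa r$, and each line $u+\C\be$ over this ball meets each root of $\cC$ once. Hence the count of roots in \eqref{count} also holds on these lines. From now on we count only roots inside the contour of $\cC$.

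By \eqref{count} and \eqref{simple}, for real $w$ the function $f_{N_2}$ has $J+O(n^2)$ roots, of total jump $\pm J+O(n^2)$. So, up to $O(n^2)$ exceptions, they are real and their jumps equal $\iota(\cC_i)$ times their multiplicities.

\smallskip\noindent\emph{The new sheet.}
On the line $u+\C\be$, let $\Psi(u)$ be the sum of the $\tau$-coordinates of the roots of $f_{N_1+q}$, minus the same sum for $f_{N_1}$. It is holomorphic, and real for real $u$.

By Lemma \ref{AP}, on the contour $f_{N_1+q}/f_{N_1}$ equals a translate of $f_{n+q}/f_n$ times $\exp o(1)$. So it has winding number $1$, and its logarithmic derivative is at most $n^C/(hr)$. The contour has length at most $n^Ch$. Therefore
\[
|\Psi-\tau_\varphi|=\frac1{2\pi}\Big|\oint(\tau-\tau_\varphi)\,d\log\frac{f_{N_1+q}}{f_{N_1}}\Big|\le\frac h{r^2}.
\]
By Cauchy's estimates, $\cG=\{\tau=\Psi(u)\}$ is a graph $\zeta=\tilde\varphi(w)$ near $V$, and $\tilde\varphi-\varphi$ is small in $C^2$.

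\smallskip\noindent\emph{The ladder.}
Let $u$ be real and lie in a clear cube, both for $(\Phi,\delta)$ and for $(\Phi',\delta')$. By \eqref{clear}, this excludes a set of measure at most $\delta^{1/5}$. By (G$'$), the line is good outside a set whose components have diameter at most $\delta'^{1/5}$.

Apply \eqref{ap2} with $n=N_1$, $p=q$ and $J'=(N_2-N_1)/q$ factors, recalling that $q\alpha\equiv b\be$. By the argument principle, the roots of
\[
f_{N_2}\prod_{j=1}^{J'-1}f_{N_1}(\cdot+jb\be)\qquad\text{and}\qquad\prod_{j=0}^{J'-1}f_{N_1+q}(\cdot+jb\be)
\]
can be matched within $\delta'^{1/5}$.

Project the roots to the cylinder $\C/b\Z$, and group together those linked by steps of at most this length. Suppose a group contains $k_1$, $k_1+k'$ and $k_2$ roots of $f_{N_1}$, $f_{N_1+q}$ and $f_{N_2}$, respectively. Then
\[
k_2=k_1+J'k'.
\]
Since $k_2\ge0$ and $k_1\le CN_1<J'$, we have $k'\ge0$. The numbers $k'$ sum to the winding number $1$. So exactly one group has $k'=1$, and all others have $k'=0$. By the definition of $\Psi$, this group is located at $\Psi(u)$. Hence all but $CN_1$ roots of $f_{N_2}$ on the line lie within $\delta'^{1/6}$ of $\Psi(u)+b\Z$.

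\smallskip\noindent\emph{Jets of the ladder.}
Cover the real roots over $V$ that satisfy \eqref{slope} by the pieces from the proof of Lemma \ref{crofton}. A piece is a graph $\tau=\tau(u)$, and $\tau(u)-\Psi(u)$ varies by much less than $b$ on it. Keep the piece if, for some integer $j$,
\[
|\tau(u)-\Psi(u)-jb|\le\delta'^{1/6}
\]
for at least half of the real $u$ in a ball containing its projection. The other pieces have mass at most $C\kappa^{-m}(N_1+J\delta^{1/5})$, which is $J$ times a small quantity.

On a kept piece, truncate the Taylor series of $\tau-\Psi-jb$ at degree $c\log(1/\delta')$ and apply the Remez inequality. This bounds the function by $\delta'^c$ on a complex ball. So the jet of the piece agrees with that of $\cG$ at the same $u$, up to $\delta'^c$.

The roots we have kept have mass $J(|V|-\text{small})$, and each line carries at most $J+O(n^2)$ of them. Let $\pi$ be the image of $dw|_V$ under the projection of $\cG$ to the $u$-space. By the area formula, the distribution of these roots in $u$ is at most $J(1+\text{small})\pi$, apart from a boundary layer of small measure. Comparing total masses, it equals $J\pi$ up to $J$ times a small error in total variation. Their slopes are thus distributed as $J(\nabla\tilde\varphi)_*(dw|_V)$, up to this error and a displacement by $\delta'^c$. On $Q_1$, the density of $(\nabla\tilde\varphi)_*(dw|_V)$ is at least $a_i-Ct$.

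\subsection*{Step 6: conclusion}
Let $G_i$ be the part of $\bar\nu$ given by the roots kept in Step 5, over the $q$ clusters in the orbit of $\cC_i$. These roots are real, and their Hessians lie within $t+1/n$ of $K_i$. Their contribution to $\bar\sigma$ is $\iota(\cC_i)G_i$, up to a small error.

Choose cutoffs $\omega_i^+$ equal to $1$ within $t+1/n$ of $K_i$ and supported within $t+2/n$ of $K_i$. Fill $(1-1/n)Q_1$ with cubes $Q'$ of side $(n^+)^{-B}$. We apply \eqref{reduce} to sums $\sum\pm\chi_{Q'}$ and $\sum\pm\chi_{Q'}\omega_i^+$, and we use Step 5 and Lemma \ref{reg}. Since small quantities are much less than $|Q_1|/n^2$, all but a fraction $1/n$ of the cubes satisfy the following, for all $i$.
\begin{itemize}
\item $\mu_{n^+}$ and $\bar\mu$ agree on $\chi_{Q'}$ and on $\chi_{Q'}\omega_i^+$ up to $|Q'|/n$.
\item $G_i(\chi_{Q'})\ge(a_i-Ct)|Q'|$, and the error in its signed contribution is at most $|Q'|/n$.
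\item $\|\sigma_{n^+}^{\omega_i^+}-c_i(Q')ds\|_{Q'}\le|Q'|/n^+$.
\end{itemize}

By \eqref{total}, one of these cubes has $\bar\nu(\chi_{Q'})\le(a+t+C/n)|Q'|$. This gives \eqref{Pa} at scale $n^+$.

On this cube, the positive measure $\bar\nu-\sum_iG_i$ gives $\chi_{Q'}$ at most $Ct|Q'|$. It dominates the remaining part of $\bar\sigma$. Hence $|c_i(Q')|\ge a_i-Ct$, with $C$ independent of $C_1$. Taking $C_1$ to be at least this constant gives \eqref{Pb} at scale $n^+$. $\hfill\Box$

\section{Examples}\label{examples}
\subsection*{Proofs of Theorems \ref{main} and \ref{maind}}
By compactness of $\mathcal E$, it suffices to check the hypotheses of Theorem \ref{general} at each $E_0\in\mathcal E$. In Theorem \ref{main}, put $\lambda_1=\lambda_2=1$.

Take $\xi=(1,0,\dots,0)$. The points in (A) are given by
\[
\cos2\pi x_j=\epsilon_j\in\{\pm1\}\quad(j\ge2),\qquad2\lambda_1\cos2\pi x_1=E_0-2S,\qquad S=\sum_{j\ge2}\epsilon_j\lambda_j.
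\]
Such points exist: take all $\epsilon_j$ with the sign of $E_0$. The Hessian of the graph at such a point is diagonal, with entries $-2\pi\epsilon_j\lambda_j/(\lambda_1\sin2\pi x_1)$. Two distinct points can have equal Hessians only if their signs $\epsilon_j$ are opposite and $|E_0-2S|=|E_0+2S|$. This is impossible, since $E_0\ne0$ and $S\ne0$. So (A) holds.

In Theorem \ref{maind}, given $\be$, let $i$ be the first index at which $|e_i|$ is maximal. For large $T$, the $i$-th term of $v$ dominates all the others on $\R^d+iT\be$. So (B) holds. $\hfill\Box$

\subsection*{Proof of Corollary \ref{dualcor}}
Take $W=2\cos2\pi\theta$ and $\eps=1/\lambda$. For rational $\alpha$, we have shown that each $E\in\mathcal E$ lies in the spectrum of $\eps\Delta+v(x+j\alpha)$ for some $x$. This passes to all $\alpha$ by the localization argument at the end of Section 3. For a minimal shift, the spectrum does not depend on $x$. $\hfill\Box$

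\subsection*{A gap at zero}
For $\alpha=(\frac12,\dots,\frac12)$, $\theta=0$ and $W=\cos2\pi\theta$, we recover Kr\"uger's potential $\eps(-1)^{n_1+\dots+n_d}$ \cite{Kru}. It anticommutes with the nearest-neighbor hopping, so $H_{\alpha,\theta}^2\ge\eps^2$. Thus $0$ must be excluded in Theorems \ref{main} and \ref{maind}.

\appendix
\section{}
\subsection*{Proof of Lemma \ref{oned}}
The Riesz representation gives
\[
u(\tau)\ge-CA+\int\log\frac{|\tau-\tau'|}{10\ell}\,d\mathfrak m(\tau'),\qquad|\tau|\le2\ell,
\]
with $\|\mathfrak m\|\le CA$. Let $J=\lfloor\ell/b\rfloor+1$ and $\phi(\tau)=\max(1,b/\dist(\tau,b\Z))$. Averaging over $J$ translates,
\[
\frac1J\sum_{j=0}^{J-1}u(\tau+jb)\ge-CA-\frac1J\int\log\phi(\tau-\tau')\,d\mathfrak m(\tau').
\]
The averages of $\phi$ over discs of radius $\ell$ are bounded. By Jensen's and Chebyshev's inequalities, the last integral exceeds $J\|\mathfrak m\|$ only on a set of area at most $C\ell^2e^{-J}$. $\hfill\Box$

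\subsection*{Proof of Lemma \ref{pos} for the Laplacian on $\Z^2$}
Here $v=4\cos\pi(z_1-z_2)\cos\pi(z_1+z_2)-E$ with $E\ne0$. Reflecting $z_2$, we may assume that $\delta:=|e_1-e_2|\le|e_1+e_2|$; these two numbers sum to $2$. Let $\rho=(p_1-p_2)/q$ have denominator $q_0$. Put
\[
\xi_j(\tau)=z_1-z_2+j\rho+(e_1-e_2)(\tau+jb/q),\qquad\langle\xi\rangle=\min\big(1,\dist(\xi,\tfrac12+\Z)\big),
\]
and $v_j=v(z+\tau\be+j\alpha)$. Then
\[
|v_j+E|\le Ce^{2\pi|\Im\tau|}\langle\xi_j(\tau)\rangle,
\]
and the two sides are comparable for $|\Im\tau|\ge1$.

We will find $T\le C\log\Lambda$ and $n'\le n$ such that the function $U_n(z+\tau\be)-2\pi n'|\Im\tau|$ is at most $Cn$ on a half-disc of radius $2T$, and at least $-Cn$ at its point $\pm iT$. The two-constants theorem then gives the required $\tau\in[-2T,2T]$.

Let $\gamma=\min_j\langle z_1-z_2+j\rho\rangle$ and $\omega=(\kappa/q_0)^3$, where $\kappa$ is a small constant.

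\smallskip\noindent\emph{Case 1: $\gamma+\delta\Lambda\le\omega$.}
Let $e^{2\pi T}=q_0/\kappa$. For $j$ in the residue class modulo $q_0$ that attains $\gamma$, we have $|v_j+E|\le C\kappa\le|E|/2$ on the whole half-disc. Let $n'$ be the number of the other indices. For these, $\langle z_1-z_2+j\rho\rangle\ge1/(2q_0)$, so at $\tau=iT$
\[
|v_j|\ge ce^{2\pi T}\langle z_1-z_2+j\rho\rangle.
\]
The logarithms of the last factors sum to at least $-Cn$. Both bounds now follow from \eqref{diag}.

\smallskip\noindent\emph{Case 2: $\gamma+\delta\Lambda>\omega$.}
Let $n'=n$ and $T=C\log(\Lambda/\omega)$. Choose $\tau=\pm iT$ so that $(e_1-e_2)\Im\tau$ and $\Im(z_1-z_2)$ do not have opposite signs. If $\delta\Lambda\ge\omega/3$, then $\langle\xi_j\rangle\ge\min(1,\delta T)\ge\omega/(3\Lambda)$. Otherwise $\langle\xi_j\rangle\ge\gamma-\delta\Lambda\ge\omega/3$. Hence $|v_j|\asymp e^{2\pi T}\langle\xi_j\rangle$ for all $j$. By \eqref{diag}, it remains to show that $\sum_j\log\langle\xi_j\rangle\ge-Cn$.

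Over $q_0$ consecutive indices, the parameter $y=jb/q$ moves by at most $1$. Since $|\Im\xi_j|\ge\delta$, freezing $y$ changes $\langle\xi_j\rangle$ by a bounded factor. So such a block contributes at least $-Cq_0+\log D(y)$, where
\[
D(y)=\min_k\langle z_1-z_2+k\rho+(e_1-e_2)(\tau+y)\rangle.
\]
The mean of $\log D$ over $[0,\Lambda]$ is at least $-C\log(1/\omega)$. Indeed, either $D\ge\omega/3$, or the real part of the argument sweeps an interval of length at least $\omega/3$. Since $\log(1/\omega)\le Cq_0$, the claim follows. $\hfill\Box$

\end{document}
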